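# Absolutely continuous spectrum on ℤ² for Gaussian potentials with arbitrarily slow power decay

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the lattice Schrödinger operator on $\mathbb Z^2$ with an independent Gaussian potential of size $\lambda|x|^{-\sigma}$. For $0<\sigma\le\frac12$ and small $\lambda$, T. Chen proved finite lower bounds on the localization length. We prove that the localization length is infinite: for all $0<\sigma\le\frac12$ and all $\lambda>0$, the spectrum in $[-4,4]$ is almost surely purely absolutely continuous. For $\sigma=0$, the same argument gives a lower bound exceeding every power of $1/\lambda$.

## 1. Introduction

Let $(\Delta f)(x)=\sum_{y\sim x}f(y)$ on $\ell^2(\mathbb Z^2)$, let $\omega_x$ be independent standard Gaussians, and put
$$H=\Delta+\lambda v_x\omega_x .$$
The main example is $v_x=\langle x\rangle^{-\sigma}$, where $\langle x\rangle=(1+|x|^2)^{1/2}$. Let $\mu_x$ be the spectral measure of $H$ at $\delta_x$.

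### Previous results

* For $\sigma>\frac12$, Bourgain [B] proved purely absolutely continuous spectrum away from the energies $0,\pm4$, for small $\lambda$ and with high probability.
* For $0<\sigma\le\frac12$ and small $\lambda$, Chen [C] bounded the localization length below by $2^{\lambda^{-1/4+\epsilon}}$ if $\sigma=\frac12$, and by $\lambda^{-(2-\epsilon)/(1-2\sigma)}$ if $\sigma<\frac12$. His theorem concerns the proportion of localized eigenfunctions in large boxes, so it does not exclude eigenvalues of $H$. Indeed, [C] suspects a significant point spectrum for $\sigma<\frac12$. The survey [DK] lists decay even slightly slower than $|x|^{-1/2}$ as an open problem.
* For $\sigma=0$, Schlag, Shubin and Wolff [SSW] obtained the lower bound $\lambda^{-2+\epsilon}$. Black, Drogin and Hernández [BDH] improved it to $\lambda^{-2-1/13+\epsilon}$.

To my knowledge these are the best previous delocalization results for this model. Two recent preprints announce absolutely continuous spectrum for weakly disordered Anderson models in dimensions $d\ge3$ [O1] (see also [JL]) and pure point spectrum in dimension two [O2]. They concern stationary potentials and are not used here.

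### New results

**Theorem 1.** Suppose that $v>0$, that $v\in\ell^p(\mathbb Z^2)$ for some $p<\infty$, and that $v^{-2}$ is Lipschitz. Let $\lambda>0$. Then almost surely, for every $x$, the restriction of $\mu_x$ to $[-4,4]$ is equivalent to Lebesgue measure. In particular, the spectrum of $H$ in $[-4,4]$ is purely absolutely continuous and fills this interval.

The hypotheses hold for $v_x=\langle x\rangle^{-\sigma}$ with any $0<\sigma\le\frac12$. More generally, they hold for these $\sigma$ if $v\asymp\langle x\rangle^{-\sigma}$ and $|\nabla v|\le C\langle x\rangle^{-1-\sigma}$, which is the kind of dyadic smoothness assumed in [C]. Thus, in Chen's whole range of exponents, $H$ has no $\ell^2$ eigenfunction with energy in its essential spectrum $[-4,4]$. No smallness of $\lambda$ is needed.

**Theorem 2.** Let $v\equiv1$, let $I\subset(-4,4)\setminus\{0\}$ be a compact interval, and let $N\ge2$. For $0<\lambda<\lambda_0(I,N)$, with probability at least $1-\lambda^N$,
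$$\mu_x([E-\lambda^N,E+\lambda^N])\le C_I\lambda^N\qquad\text{for all }E\in I,\ |x|\le\lambda^{-N}.$$

On this event, every normalized eigenfunction with eigenvalue in $I$ satisfies $|\psi(x)|^2\le C_I\lambda^N$ for $|x|\le\lambda^{-N}$. It therefore has mass $O(\lambda^{N/3})$ in each ball of radius $\lambda^{-N/3}$ in that region.

Both theorems follow from one estimate.

**Proposition 3.** Let $I$ be as above and let $C_0,r,N\ge1$. The following holds if $\varepsilon_0>0$ is small enough in terms of these data. Let $0<\eta\le\varepsilon_0$, let $\Omega\subset\mathbb Z^2$ be finite, and let $u^0:\mathbb Z^2\to[\eta,\varepsilon_0]$ satisfy
$$u^0=\eta\ \text{ off }\Omega,\qquad \Big|\frac1{u^0_x}-\frac1{u^0_y}\Big|\le C_0|x-y|,\qquad \sum_{x\in\Omega}(u_x^0)^r\le1. \tag{1}$$
Let $V_x$ be independent centered Gaussians of variance $u_x^0-\eta$. Then for each $E\in I$, with probability at least $1-\varepsilon_0^N$,
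$$C_I^{-1}\le\operatorname{Im}(\Delta+V-E-i\eta)^{-1}_{xx}\le C_I\qquad\text{for all }x\in\Omega .$$

### Method and credits

Heuristically, the particle diffuses with diffusivity $|x|^{2\sigma}$, and such a planar diffusion is transient for every $\sigma>0$.

We generate $V$ by Brownian motions while removing an absorbing potential $w$. This is a version of the characteristic flow of random matrix theory [vSW, YY, DYYY]. As in [BDH], an $\ell^4$ norm of the resolvent $G$ controls its fluctuations.

The main point is to follow the electrical network with conductances $w_xw_y|G_{xy}|^2$. The fluctuations of its Dirichlet form are small *relative to the form itself*, so a Sobolev inequality expressing transience survives the whole flow. That inequality in turn controls the $\ell^4$ norm, in the manner of Nash.

We also use classical arguments of Combes–Thomas, Tomas–Stein, Mourre and Simon–Wolff, and the trace-moment proof of the noncommutative Khintchine inequality.

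## 2. Deterministic estimates

Fix $I,C_0,r$ and $E\in I$. Unless stated otherwise, constants $C,c>0$ depend only on $I,C_0,r$. Functions on $\mathbb Z^2$ act by multiplication, and functions on $\mathbb T^2$ act as Fourier multipliers. We write $\nabla$ for the forward difference gradient, $\|\cdot\|$ for the $\ell^2$ norm or operator norm, and $S_p$ for the Schatten classes.

### 2.1 The free operator

The symbol of $\Delta$ is $e(k)=2\cos k_1+2\cos k_2$. For $0<|E'|<4$, the level set $\mathcal C_{E'}=\{e=E'\}$ is a connected analytic curve. Its curvature is a nonzero multiple of $E'(1-\cos k_1\cos k_2)$, so it never vanishes. Put
$$R_\kappa=(\Delta-E-i\kappa)^{-1},\qquad m=\lim_{\kappa\downarrow0}(R_\kappa)_{00}.$$
The density of states is smooth and positive near $I$. Hence $|m|\asymp\operatorname{Im}m\asymp1$ and $(R_\kappa)_{00}=m+O(\kappa)$.

For $E'$ near $I$, stationary phase shows that the Fourier transform of $\delta(e(k)-E')\,dk$ is $O(\langle x\rangle^{-1/2})$. Its $E'$-derivative is $O(\langle x\rangle)$. Subtracting its value at $E'=E$ in the spectral integral gives
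$$|(R_\kappa)_{0x}|\le C\langle x\rangle^{-1/2}\log(2+|x|).$$
So $R_\kappa\delta_0$ is bounded in $\ell^5$, and Young's inequality gives $\|R_\kappa\|_{10/9\to10}\le C$. Since $\kappa R_\kappa R_\kappa^*=\operatorname{Im}R_\kappa$, we obtain
$$\|R_\kappa\delta_0\|_{10}\le C,\qquad \|R_\kappa\|_{2\to10}\le C\kappa^{-1/2}\qquad(0<\kappa\le4). \tag{2}$$

Let $\mathcal P$ be the complex span of $\cos k_j,\sin k_j$, $j=1,2$, with any fixed norm. No nonzero $P\in\mathcal P$ vanishes identically on $\mathcal C_{E'}$: the symmetries $k_j\mapsto-k_j$ eliminate the sines, and $E'\ne0$ then eliminates the cosines. By analyticity and compactness, uniformly for unit vectors $P\in\mathcal P$ and $E'$ near $I$,
$$\int_{\mathcal C_{E'}}|P|^2\ge c,\qquad \lim_{\theta\downarrow0}\operatorname{length}\{k\in\mathcal C_{E'}:|P(k)|\le\theta\}=0. \tag{3}$$

### 2.2 Absorbing potentials

A *profile* is a function $u:\mathbb Z^2\to(0,2]$ such that $\inf u>0$ and $1/u$ is $C_0$-Lipschitz. Set
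$$h_{xy}=1+C_0|x-y|(u_x+u_y)\ \ge\ \max(u_x/u_y,\ u_y/u_x).$$
Let $C_1=2\max_I(1+|m|+1/\operatorname{Im}m)$. A complex function $\Sigma$ is *admissible* for $u$ if $|\Sigma|\le C_1u$ and $w:=\operatorname{Im}\Sigma\ge u/C_1$. For such $\Sigma$ and bounded real $V$, define
$$G=(\Delta+V-E-\Sigma)^{-1},\quad T_{xy}=|G_{xy}|^2,\quad S_{xy}=(G_{xy})^2,\quad \rho_x=\operatorname{Im}G_{xx}.$$
The matrix $G$ is symmetric and satisfies the Ward identity
$$\operatorname{Im}G=G^*wG=GwG^*,\qquad\text{so that}\quad\sum_yT_{xy}w_y=\rho_x. \tag{4}$$
In particular, $\hat G=w^{1/2}Gw^{1/2}$ satisfies $\hat G^*\hat G=\operatorname{Im}\hat G$, so $\|\hat G\|\le1$.

**Lemma 4.** There are $\gamma_0,\gamma\in(0,1]$ with the following properties. If $\varphi>0$ satisfies $|\log\varphi_x-\log\varphi_y|\le\gamma_0u_x$ for $x\sim y$, and $g$ is finitely supported, then
$$\sum\varphi u|Gg|^2\le C\sum\varphi|Gg||g|. \tag{5}$$
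Moreover,
$$\sum u^{1-\beta}|Gg|^2\le C\sum u^{-1-\beta}|g|^2\qquad(0\le\beta\le\gamma), \tag{6}$$
$$\sum_yh_{xy}^\gamma u_yT_{xy}\le C|G_{xx}|. \tag{7}$$

*Proof.* By truncation and monotone convergence we may assume that $\varphi$ is bounded. Put $\psi=Gg$. The imaginary part of $\langle\varphi\psi,G^{-1}\psi\rangle=\langle\varphi\psi,g\rangle$ gives
$$\sum\varphi w|\psi|^2\le\sum\varphi|\psi||g|+\sum_{x\sim y}|\varphi_x-\varphi_y||\psi_x||\psi_y|.$$
The last sum is at most $C\gamma_0\sum\varphi u|\psi|^2$ and can be absorbed. This proves (5).

For $y\sim y'$ we have $|u_y-u_{y'}|\le Cu_y^2$. Using $u_x\le u_yh_{xy}$, we also have $|h_{xy}-h_{xy'}|\le Cu_yh_{xy}$. So $u^{-\beta}$ and $h_{x\,\cdot}^\gamma$ are allowed weights if $\gamma$ is small. The first gives (6) by Cauchy–Schwarz. The second gives (7) with $g=\delta_x$. ∎

Suppose $g\ge0$ is supported where $|G_{xx}|\le C$. Then (7) and $2g_xg_y\le g_x^2u_y/u_x+g_y^2u_x/u_y$ give the Schur bound
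$$\sum_{x,y}h_{xy}^\gamma T_{xy}g_xg_y\le C\sum g^2/u. \tag{8}$$

For real $f$ supported in a finite set $\Omega$, define
$$\mathcal E(f)=\tfrac12\sum_{x,y\in\mathbb Z^2}w_xw_yT_{xy}(f_x-f_y)^2=\tfrac12\|[f,\hat G]\|_{S_2}^2=\langle f,Lf\rangle .$$
By (4), $L=w\rho-wTw$ as a matrix on $\mathbb R^\Omega$. If $\mathcal E(f)=0$, then $f$ commutes with $G$, hence with $\Delta$, so $f$ is constant and therefore zero. Thus $L>0$, and we put $K=L^{-1}$.

### 2.3 The resolvent without randomness

In the rest of Section 2 we take $V=0$.

Suppose that $0\le\phi\le1$, that $|\nabla\phi|\le C\kappa$, and that $u\asymp\kappa$ on the set $U$ of sites within distance one of $\operatorname{supp}\phi$. Commuting $\phi$ with $\Delta$ gives
$$\phi\,Gg=R_\kappa(\phi g+\zeta),\qquad\|\zeta\|\le C\kappa\|1_UGg\|. \tag{9}$$

**Lemma 5.** Let $\Sigma$ be admissible for $u$.

1. $\|G\delta_x\|_{10}\le C$ for all $x$.
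2. If also $|\Sigma_x-\Sigma_y|\le C_0C_1u_xu_y$ for $x\sim y$, then $|G_{xx}-m|\le Cu_x^{\gamma/10}$.
3. If $\Sigma=mu$, $|b|\le u$ and $|\nabla b|\le u^2$, then $|(GbG)_{xx}|\le Cu_x^{\gamma/10}$.

*Proof.* (1) Take a smooth dyadic partition of unity $\phi_j=\vartheta(2^ju)$. Then (9) applies with $\kappa=2^{-j}$. For $\psi=G\delta_x$, bounded overlap, (2) and (4) give
$$\|\psi\|_{10}^2\le C\sum_j\|\phi_j\psi\|_{10}^2\le C+C\sum u|\psi|^2\le C+C\|\psi\|_{10}.$$

(2) Translate so that the site is $0$, and let $\kappa$ be the value of $u$ there. By part 1 we may assume $\kappa<\frac12$. For $0<\nu\le1$, the function $\Sigma+i\nu$ is admissible for the profile $\tilde u=u+\nu$. Let $G^\nu$ be the corresponding resolvent and put $\psi=G^\nu\delta_0$. Then $\partial_\nu G^\nu_{00}=i\psi^{\mathsf T}\psi$.

By part 1, by (7), and by (5) with $\varphi=e^{\gamma_0\nu|x|}$,
$$\|\psi\|_\infty\le C,\qquad\sum\tilde u^{1\pm\gamma}|\psi|^2\le C(\kappa+\nu)^{\pm\gamma},\qquad\sum\langle x\rangle^2\tilde u|\psi|^2\le C\nu^{-2}. \tag{10}$$
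In particular,
$$|\psi^{\mathsf T}\psi|\le C\nu^{\gamma-1}\kappa^{-\gamma}. \tag{11}$$

A second bound comes from a Mourre-type commutator. Define analytic functions on $\mathbb T^2$ by
$$(F_0,F_1,F_2)=\frac{(e-E,\ \partial_1e,\ \partial_2e)}{(e-E)^2+(\partial_1e)^2+(\partial_2e)^2},$$
and let $\mathsf A=F_1x_1+F_2x_2$, where $x_1,x_2$ are the position operators. Then $\mathsf A\delta_0=0$ and $[\mathsf A,\Delta]=i(1-(\Delta-E)F_0)$. Since $\psi$ decays exponentially, we may apply $\mathsf A$ to its equation. This gives
$$(\mathsf A\psi)_0=-i\psi^{\mathsf T}\psi+i\psi^{\mathsf T}(\Delta-E)F_0\psi+\psi^{\mathsf T}[\mathsf A,\Sigma]\psi .$$

The kernels of the $F_j$ decay exponentially, while $u_x/u_y$ and $\tilde u_x/\tilde u_y$ are at most $C\langle x-y\rangle$. Hence the left side is $O(1)$. So is the middle term on the right, because $(\Delta-E)\psi=\delta_0+(\Sigma+i\nu)\psi$ and $\sum\tilde u|\psi|^2\le C$. The last term is at most $C\sum\langle x\rangle u^2|\psi|^2$. Cauchy–Schwarz and (10) now yield
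$$|\psi^{\mathsf T}\psi|\le C\nu^{-1}(\kappa+\nu)^{\gamma/2}. \tag{12}$$

Put $\nu_1=\kappa^{1/4}$. Integrating (11) over $(0,\kappa^2)$ and (12) over $(\kappa^2,\nu_1)$ gives $|G_{00}-G^{\nu_1}_{00}|\le C\kappa^{\gamma/10}$. Finally, $|\Sigma_x|\le C\kappa\langle x\rangle$, so
$$|G^{\nu_1}_{00}-(R_{\nu_1})_{00}|\le C\kappa\nu_1^{-1}\|\langle x\rangle R_{\nu_1}\delta_0\|\le C\kappa\nu_1^{-3}=C\nu_1 .$$
Since $(R_{\nu_1})_{00}=m+O(\nu_1)$, part 2 follows.

(3) Apply part 2 to $\Sigma=mu+zb$ for complex $|z|\le c$, and use Cauchy's estimate at $z=0$. ∎

### 2.4 Two estimates for the initial condition

From now until the end of Section 2, $\Sigma=mu$ and $\sup u$ is small.

We use a Whitney covering. Let $\ell(x)=\lfloor(100C_0u_x)^{-1}\rfloor$. Choose a maximal family of points $x_i$ for which the squares of center $x_i$ and radius $\ell(x_i)/4$ are disjoint. Let $B_i$ be the square of center $x_i$ and radius $\ell(x_i)$, and put $\kappa_i=u_{x_i}$.

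The Lipschitz condition implies that the $B_i$ cover $\mathbb Z^2$, that $u\asymp\kappa_i$ on $10B_i$, and that the squares $10B_i$ have bounded overlap. Fix cutoffs $0\le\phi_i\le1$ equal to one on $5B_i$ and supported in $6B_i$, and a partition of unity $\vartheta_i$ supported in $2B_i$. Both can be chosen with gradients $O(\kappa_i)$.

**Lemma 6.** $\|u^{1/2}Su^{1/2}\|\to0$ as $\sup u\to0$, uniformly over profiles and $E\in I$.

*Proof.* Partition $\mathbb Z^2$ into sets $B_i'\subset B_i$ and decompose the matrix into the corresponding blocks. Fix a large $M$. Call $(i,j)$ *near* if $h_{xy}\le M$ for some $x\in B_i$, $y\in B_j$. By (8), the other blocks together have norm at most $CM^{-\gamma}$. Each index belongs to at most $C_M$ near pairs. It therefore suffices to show that, for fixed $M$, the norms of the near blocks tend to zero uniformly. Constants may now depend on $M$.

Fix a near pair. Put $\kappa=\kappa_i\asymp\kappa_j$, $R=R_\kappa$, $\phi=\max(\phi_i,\phi_j)$ and $\tilde G=\phi G\phi$. We must bound $\kappa\operatorname{tr}(f\tilde Gg\tilde G)$ for $\ell^2$-normalized functions $f,g$ supported in $B_i,B_j$.

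By (9) and (6), $\|R^{-1}\tilde G\|\le C$. By transposition, $\|\tilde GR^{-1}\|\le C$. The three-lines theorem then gives $\||R|^{-1/2}\tilde G|R|^{-1/2}\|\le C$. Thus, for any $g'\in\ell^2$,
$$\kappa|\operatorname{tr}(f\tilde Gg'\tilde G)|\le C\|f\|_\Theta\|g'\|_\Theta, \tag{13}$$
where
$$\|f\|_\Theta^2=\kappa\big\||R|^{1/2}f|R|^{1/2}\big\|_{S_2}^2=\int\Theta|\hat f|^2,\qquad\Theta(\xi)=\kappa\int|R(k)||R(k+\xi)|\,dk\le C.$$

We claim that $\sup_{|\xi|\ge\Lambda\kappa}\Theta(\xi)$ tends to zero as $\kappa\to0$ and then $\Lambda\to\infty$. By Cauchy–Schwarz, the region where $|e(k)-E|$ or $|e(k+\xi)-E|$ exceeds $M'\kappa$ contributes at most $C(1/M'+\kappa)^{1/2}$. In the remaining region,
$$|e(k)-E|\le M'\kappa,\qquad|P_\xi(k)|\le2M'/\Lambda,\qquad\text{where }P_\xi(k)=\frac{e(k+\xi)-e(k)}{|\xi|}.$$
The polynomial $P_\xi\in\mathcal P$ has norm $\asymp1$. By (3) and the coarea formula, for fixed $M'$ this region has measure $\kappa\cdot o(1)$ as $\Lambda\to\infty$. Since $|R|\le1/\kappa$, letting $M'\to\infty$ proves the claim.

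Split $g=g_{\rm lo}+g_{\rm hi}$ at frequency $\Lambda\kappa$. The claim and (13) control the contribution of $g_{\rm hi}$.

Cauchy–Schwarz in frequency gives $\|g_{\rm lo}\|_\infty\le C\Lambda\kappa$ and $\|\nabla g_{\rm lo}\|_\infty\le C\Lambda^2\kappa^2$. Apply Lemma 5(3) to a multiple of $\phi^2g_{\rm lo}$ and use $\kappa\|f\|_1\le C$:
$$\kappa|\operatorname{tr}(f\tilde Gg_{\rm lo}\tilde G)|=\kappa\Big|\sum_xf_x(G\phi^2g_{\rm lo}G)_{xx}\Big|\le C\Lambda^2\kappa^{\gamma/10}.$$
Let $\kappa\to0$ and then $\Lambda\to\infty$. ∎

Fix $q=\max(10,\ 2r+4,\ 1+1/\gamma)$, and let $q'$ be its conjugate exponent. The next lemma expresses transience. It will matter that its first term has coefficient exactly one.

**Lemma 7.** Let $u=u^0$ and $\Omega$ be as in Proposition 3, with $\varepsilon_0$ small. Then, for $g\in\mathbb R^\Omega$,
$$\langle g,Kg\rangle\le\sum\frac{g^2}{w\rho}+C\|g\|_{q'}^2 .$$

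*Proof.* **Step 1: a lower bound on the energy.** Let $\mathsf j=[f,\Delta]$. Since $[f,G]=-G\mathsf jG$, (4) gives the Kubo formula
$$2\mathcal E(f)=\operatorname{tr}(\mathsf j^*\operatorname{Im}G\ \mathsf j\operatorname{Im}G).$$
Put $P_i=\operatorname{Im}R_{\kappa_i}$. By (9), $\|R_{\kappa_i}\phi_ig\|\le C\|1_{10B_i}Gg\|$ for every $g$. Square this, multiply by $\kappa_i$ and sum over $i$. The result is $\sum_i\phi_iP_i\phi_i\le C\operatorname{Im}G$.

The trace in the Kubo formula is monotone in each of its two positive factors. Dropping nonnegative cross terms, we get
$$\mathcal E(f)\ge c\sum_i\operatorname{tr}(\mathsf j_i^*P_i\mathsf j_iP_i),\qquad\mathsf j_i=\phi_i\mathsf j\phi_i .$$

Fix $i$ and drop it from the notation. Let $a_l(x)=\phi(x)\phi(x+\mathbf e_l)\nabla_lf(x)$ for $l=1,2$. The Fourier kernel of $\mathsf j_i$ at $(k+\xi,k)$ is
$$\sum_l\hat a_l(\xi)\big(e^{-i(k_l+\xi_l)}-e^{ik_l}\big).$$
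As a function of $k$, this is an element of $\mathcal P$ of norm $\asymp|\hat a(\xi)|$. On $\{|e(k)-E|\le\kappa\}$ we have $P(k)\ge1/(2\kappa)$ and $P(k+\xi)\ge c\kappa/(\kappa^2+|\xi|^2)$. So (3) gives
$$\operatorname{tr}(\mathsf j_i^*P_i\mathsf j_iP_i)\ge c\kappa\|a\|_-^2,\qquad\|a\|_-^2:=\int\frac{|\hat a(\xi)|^2}{\kappa^2+|\xi|^2}\,d\xi .$$

**Step 2: a local Poincaré inequality.** Let $\ell=\ell(x_i)\asymp1/\kappa$. Define a polynomial $\mathsf p$ of degree $\ell$ by
$$\mathsf p(8\sin^2\theta)=\frac{\sin((2\ell+1)\theta)}{(2\ell+1)\sin\theta}.$$
For $s\in[0,8]$ it satisfies $|\mathsf p(s)|\le C/(1+\ell\sqrt s)$ and $|1-\mathsf p(s)|\le C\min(1,\ell^2s)$.

Let $\mathsf r(s)=(1-\mathsf p(s))/s$ and $\mathcal L=\nabla^*\nabla=4-\Delta$. The operators $\mathsf p(\mathcal L)$ and $\mathsf r(\mathcal L)$ have range at most $\ell$, and $a=\nabla f$ on the edges of $5B_i$. Hence, on $3B_i$,
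$$f-\mathsf p(\mathcal L)f=\mathsf r(\mathcal L)\nabla^*a,\qquad\nabla\mathsf p(\mathcal L)f=\mathsf p(\mathcal L)a .$$
By Plancherel, the right sides have norms at most $C\|a\|_-$ and $C\ell^{-1}\|a\|_-$, respectively. Apply the ordinary Poincaré inequality on $3B_i$ to $\mathsf p(\mathcal L)f$. With $\bar f_i$ the mean of $f$ on $3B_i$, we get $\|f-\bar f_i\|_{\ell^2(3B_i)}\le C\|a\|_-$. By Step 1,
$$\sum_i\kappa_i\|f-\bar f_i\|^2_{\ell^2(3B_i)}\le C\mathcal E(f). \tag{14}$$

**Step 3: a Sobolev inequality.** Put $\tilde f=\sum_i\vartheta_i\bar f_i$. Since $\nabla\tilde f(x)=\sum_i\nabla\vartheta_i(x)(\bar f_i-f_x)$, (14) implies
$$\sum u|f-\tilde f|^2+\sum u^{-1}|\nabla\tilde f|^2\le C\mathcal E(f).$$
The function $\nabla\tilde f$ is supported in the union $U$ of those $3B_i$ that meet $\Omega$. By bounded overlap and (1), $\sum_Uu^{r+2}\le C\sum_\Omega u^r\le C$. The Sobolev inequality on $\mathbb Z^2$ and Hölder's inequality give
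$$\|\tilde f\|_q\le C\|\nabla\tilde f\|_{2q/(q+2)}\le C\|u^{-1/2}\nabla\tilde f\|\,\|1_Uu^{1/2}\|_q\le C\mathcal E(f)^{1/2}.$$
Now $\langle g,Kg\rangle=\sup_f\langle g,f\rangle^2/\mathcal E(f)$. Splitting $f=(f-\tilde f)+\tilde f$, we conclude that
$$\langle g,Kg\rangle\le C\sum g^2/u+C\|g\|_{q'}^2. \tag{15}$$

**Step 4: the sharp coefficient.** By Lemma 5(1), the rows and columns of $T$ are bounded in $\ell^{q/2}$. Hence $\|T\|_{q'\to q}\le C$. Also, by Hölder,
$$|(Tuf)_x|^q\le\Big(\sum_yT_{xy}u_y(u_y/u_x)^{1/(q-1)}\Big)^{q-1}\sum_yu_xT_{xy}|f_y|^q .$$
So (7) gives $\|uT\|_{q'\to q'}=\|Tu\|_{q\to q}\le C$.

By Lemma 5(2), $\rho\asymp1$. Restrict all matrices to $\Omega$ and put $g_1=g/\rho$ and $g_2=wTg_1$. Expanding $K=(w\rho-wTw)^{-1}$ twice gives
$$\langle g,Kg\rangle=\sum\frac{g^2}{w\rho}+\langle g_1,Tg_1\rangle+\langle g_2,Kg_2\rangle .$$
The middle term is at most $C\|g\|_{q'}^2$. So is the last, by (15), because $\|g_2\|_{q'}\le C\|g\|_{q'}$ and $\sum g_2^2/u\le C\|g_2\|_{q'}\|Tg_1\|_q$. ∎

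## 3. Proof of Proposition 3

Let $W_a$, $a\in\Omega$, be independent standard Brownian motions.

### 3.1 A matrix martingale inequality

**Lemma 8.** Let $p\ge1$ be an integer and let $\tau\ge t_0$ be a bounded stopping time. Let $A_t$ be an adapted, absolutely continuous, positive definite matrix process with $\dot A\ge0$. Suppose that $X_{t_0}=0$ and that, up to time $\tau$,
$$dX=A^{1/2}\Big(b\,dt+\sum_ab_a\,dW_a\Big)A^{1/2},\qquad\|b\|+\Big\|\sum_ab_a^2\Big\|_{S_p}\le\beta(t).$$
Here $b,b_a$ are adapted real symmetric matrices, and $\beta$ is deterministic with integral $\bar\beta$. Then, for $\theta\ge2\bar\beta$,
$$\mathbb P\big(\|A_\tau^{-1/2}X_\tau A_\tau^{-1/2}\|\ge\theta\big)\le(8p\bar\beta/\theta^2)^p .$$

*Proof.* Since $A$ increases, the drift part of $X_\tau$ lies between $-\bar\beta A_\tau$ and $\bar\beta A_\tau$. It remains to treat $b=0$ with threshold $\theta/2$.

Put $U=A^{-1/2}XA^{-1/2}$ and $\Phi=\operatorname{tr}U^{2p}=\operatorname{tr}(A^{-1}X)^{2p}$. The variation of $A$ contributes $-2p\operatorname{tr}(A^{-1/2}\dot AA^{-1/2}U^{2p})\le0$ to the drift of $\Phi$. The Itô term is
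$$p\sum_a\sum_{j=0}^{2p-2}\operatorname{tr}(U^jb_aU^{2p-2-j}b_a)\le2p^2\operatorname{tr}\Big(U^{2p-2}\sum_ab_a^2\Big)\le2p^2\beta\,\Phi^{1-1/p}.$$
The first inequality is the AM–GM inequality in an eigenbasis of $U$, and the second is Hölder's inequality. Localization, Jensen's inequality and integration give $\mathbb E\Phi_\tau\le(2p\bar\beta)^p$. Now apply Markov's inequality. ∎

### 3.2 The flow

Write $\varepsilon=e^{-t}$ for $t\in[t_0,t_1]$, where $e^{-t_0}=\varepsilon_0$ and $e^{-t_1}=\eta$. Put
$$u_x=\min(u_x^0,\varepsilon),\qquad\chi_x=1\{u_x^0>\varepsilon\}.$$
Then $u$ is a profile and $\dot u=-\chi u$. Call a site $a$ *active* if $\chi_a=1$. Active sites lie in $\Omega$ and have $u_a=\varepsilon$. **All sums over $a$ below run over active sites.** By (1),
$$\#\{x\in\Omega:u_x^0>\theta\}\le\theta^{-r},\qquad\sum_{x\in\Omega}u_x^s\le\varepsilon^{s-r}\quad(s\ge r). \tag{16}$$

Starting from $V=0$ and $n\equiv m$, define
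$$dV_x=\chi_x\sqrt\varepsilon\,dW_x,\qquad G=(\Delta+V-E-un)^{-1},\qquad Y_x=G_{xx}-n_x,\qquad\dot n=\chi Y .$$
For each Brownian path this is a finite-dimensional ODE for $n$, locally well posed while $\operatorname{Im}n>0$. At time $t_1$, the potential $V$ has the law required in Proposition 3.

We use the notation of §2.2 with $\Sigma=un$. Since $\dot\Sigma=\varepsilon\chi(Y-n)$, Itô's formula gives
$$dG_{xy}=-\sqrt\varepsilon\sum_aG_{xa}G_{ay}\,dW_a+D_{xy}\,dt,\qquad D=2\varepsilon\,G\chi YG. \tag{17}$$

Choose parameters in the following order:

1. $\alpha=1/(300q)$, so that $300\alpha\le\gamma$;
2. an integer $p$ with $\alpha p\ge N+r+1$;
3. a small $\delta\le\min(\frac12,\frac14\min_I\operatorname{Im}m)$;
4. a small $\varepsilon_0$.

Constants $C$ do not depend on $p,\delta,\varepsilon_0,\eta$ or $\Omega$. Constants $C'$ may also depend on $p$ and $\delta$.

Define the following vectors and matrices indexed by $\Omega$:
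$$\Psi_x=\sum_{y\in\Omega}u_y^{1-40\alpha}T_{xy}^2,\qquad\tilde Y=\varepsilon^\alpha u^{-12\alpha}Y,\qquad J=u^{1/2}Su^{1/2},\qquad A_t=K_{t_0}+\int_{t_0}^t\varepsilon\chi w^{-2}.$$
Consider five conditions:

* **(a)** $|G_{xy}(t)-G_{xy}(t_0)|\le\delta$ for all $x,y\in\Omega$;
* **(b)** $\Psi_x\le u_x^{-8\alpha}$ for all $x\in\Omega$;
* **(c)** $\|\tilde Y\|_p\le1$;
* **(d)** $\|J\|\le\delta$;
* **(e)** $\|A^{-1/2}(K-A)A^{-1/2}\|\le\delta$.

They all hold strictly at $t_0$. Indeed, Lemma 5 and Hölder's inequality give
$$\Psi_x(t_0)\le\Big(\sum_yu_yT_{xy}\Big)^{1-40\alpha}\Big(\sum_yT_{xy}^{1+1/(40\alpha)}\Big)^{40\alpha}\le C,\qquad|\tilde Y_x(t_0)|\le(u^0_x)^{2\alpha},$$
and Lemma 6 gives $\|J(t_0)\|\le\delta/8$.

Let $\tau$ be the first time at which equality occurs in one of (a)–(e), or $t_1$ if there is no such time. Up to $\tau$ we have $|G_{xx}-m|\le2\delta$ on $\Omega$. Since $n_x$ is an average of $m$ and past values of $G_{xx}$, also $|n_x-m|\le2\delta$. So the flow exists and $\Sigma$ is admissible up to $\tau$.

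We will show that, for each of the five conditions, equality at time $\tau$ has probability at most $C'\varepsilon_0^{\alpha p}$.

### 3.3 Consequences of the five conditions

From now on $t\le\tau$, and $x,y\in\Omega$ unless stated otherwise. By (a) and Lemma 5, $|G_{xy}|\le C$. Thus the right side of (7) is bounded, and (8) applies on $\Omega$.

**Fourth moments.** Let $Q_x=\sum_{y\in\Omega}u_yT_{xy}^2$. If we insert the factor $(u_y/u_x)^{-40\alpha}$ in this sum, it is at most $u_x^{32\alpha}$, by (b). If we insert $(u_y/u_x)^{280\alpha}$, it is at most $C$, by (7). Hölder's inequality with exponents $8/7$ and $8$ gives
$$Q_x\le Cu_x^{28\alpha}. \tag{18}$$

**The drift.** By (c), $|Y_a|\le\varepsilon^{11\alpha}$ at active sites. Cauchy–Schwarz and (6) give
$$|D_{xy}|\le C\varepsilon^{11\alpha},\qquad\sum_yu_y^{1-\beta}|D_{xy}|^2\le C\varepsilon^{22\alpha-\beta}\quad(0\le\beta\le\gamma). \tag{19}$$

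**A Nash inequality.** We have $\varepsilon\chi w^{-2}=(\operatorname{Im}n)^{-2}\frac d{dt}u^{-1}$, and both $\operatorname{Im}n$ and $\rho$ equal $\operatorname{Im}m+O(\delta)$. So (e) and Lemma 7 give
$$\langle g,Kg\rangle\le(1+C\delta)\sum\frac{g^2}{w\rho}+C\|g\|_{q'}^2. \tag{20}$$
Expanding $(K-(w\rho)^{-1})L(K-(w\rho)^{-1})\ge0$ shows that $K\ge(w\rho)^{-1}+\rho^{-1}T\rho^{-1}$. Comparing this with (20), we obtain
$$\langle g,Tg\rangle\le C\delta\sum g^2/u+C\|g\|_{q'}^2\qquad(g\in\mathbb R^\Omega). \tag{21}$$

### 3.4 Condition (a)

By (19), the total drift of $G_{xy}$ is at most $C\varepsilon_0^{11\alpha}\le\delta/2$. The rate of its quadratic variation is at most
$$\sqrt{Q_xQ_y}\le C\varepsilon^{4\alpha}(u_x^0u_y^0)^{12\alpha}.$$
By the Burkholder–Davis–Gundy inequality, its martingale part reaches $\delta/2$ with probability at most $C'(u^0_xu_y^0)^{6\alpha p}$. Summing over $x,y$ with (16) gives the required bound.

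### 3.5 Condition (b)

Fix $x$, write $\Psi=\Psi_x$, and put
$$\Upsilon=\varepsilon\sum_{y\in\Omega}\sum_au_y^{1-40\alpha}T_{xy}T_{xa}T_{ay}.$$
By (19), $\sum_yu_y^{1-40\alpha}|D_{xy}|^4\le C\varepsilon^{4\alpha}$. The weights $u_y^{1-40\alpha}$ decrease in time. So (17) and Hölder's inequality show that the drift of $\Psi$ is at most $C\varepsilon^\alpha\Psi^{3/4}+6\Upsilon$. By Cauchy–Schwarz, the rate of its quadratic variation is at most $16\Psi\Upsilon$.

Let $g_y=u_y^{1-20\alpha}T_{xy}$. Then $\sum g^2/u=\Psi$. Since $T_{xy}\le C$ and $\sum_yu_yT_{xy}\le C$, we also have $\|g\|_{q'}\le C\varepsilon^{1/q-20\alpha}\le\sqrt\delta$. By Cauchy–Schwarz, (8) and (21),
$$\Upsilon=\sum_{y,a}\Big(\frac{u_a}{u_y}\Big)^{20\alpha}g_yT_{ya}g_a\le C\Psi^{1/2}\langle g,Tg\rangle^{1/2}\le C\sqrt\delta\,(1+\Psi).$$

The drift of $(1+\Psi)^p$ is therefore at most $Cp^2\sqrt\delta\,(1+\Psi)^p$. Choose $\delta$ so that $Cp\sqrt\delta\le\alpha$. Then $(\varepsilon^\alpha(1+\Psi))^p$, stopped at $\tau$, is a nonnegative supermartingale with initial value at most one.

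If $\Psi_x=u_x^{-8\alpha}$ at time $\tau$, this supermartingale is at least $(u_x^0)^{-7\alpha p}$. That event has probability at most $(u_x^0)^{7\alpha p}$. Now sum over $x$ with (16).

### 3.6 Condition (c)

By (17),
$$d\tilde Y=\big[-\alpha-(1-12\alpha)\chi+2\mathcal S_{12\alpha}\big]\tilde Y\,dt+d\mathcal M,\qquad\mathcal S_z:=(\varepsilon/u)^zS\,\varepsilon\chi .$$
Here $\mathcal M_x$ is a martingale whose quadratic variation has rate at most $u_x^{-24\alpha}Q_x\le Cu_x^{4\alpha}$.

On the line $\operatorname{Re}z=-\frac12$ we have $\|\mathcal S_z\|_{2\to2}=\|J\chi\|\le\delta$. On the line $\operatorname{Re}z=\gamma$, (7) gives $\|\mathcal S_z\|_{\infty\to\infty}\le C$. Stein's interpolation theorem gives $\|\mathcal S_z\|_{p\to p}\le C\delta^{2/p}$ at $z=\gamma(1-2/p)-1/p$.

This value of $z$ exceeds $12\alpha$, and $\varepsilon/u\ge1$. So the same bound holds for $\mathcal S_{12\alpha}$. Choose $\delta$ so small that $\|\mathcal S_{12\alpha}\|_{p\to p}\le\alpha/4$. By Itô's formula, Young's inequality and (16), the drift of $\|\tilde Y\|_p^p$ is at most
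$$-\frac{\alpha p}2\|\tilde Y\|_p^p+Cp^2\sum_x|\tilde Y_x|^{p-2}u_x^{4\alpha}\le C'\sum_xu_x^{2\alpha p}\le C'\varepsilon^{\alpha p}.$$
The initial value is at most $\varepsilon_0^{\alpha p}$. Hence $\mathbb E\|\tilde Y_\tau\|_p^p\le C'\varepsilon_0^{\alpha p}$, and Markov's inequality gives the required bound.

### 3.7 Condition (d)

Let $\tilde G$ be the restriction of $u^{1/2}Gu^{1/2}$ to $\Omega$, and let $\mathsf g_a$ be the diagonal matrix with entries $G_{xa}$, $x\in\Omega$. By (17),
$$dJ=\big[J\chi J-\tfrac12(\chi J+J\chi)+J'\big]dt+\sum_aJ_a\,dW_a,$$
where
$$J'_{xy}=2\sqrt{u_xu_y}\,G_{xy}D_{xy},\qquad J_a=-2\sqrt\varepsilon\,\mathsf g_a\tilde G\mathsf g_a .$$
By (19), $\sum_yu_y|G_{xy}D_{xy}|\le C\varepsilon^{11\alpha}$. So Schur's test gives $\|J'\|\le C\varepsilon^{11\alpha}$.

The matrix $P=\tilde G\tilde G^*$ satisfies $(P^2)_{xx}\le CP_{xx}\le Cu_x$. Hence
$$\|\mathsf g_a\tilde G\|^4\le\sum_{x,y}T_{xa}T_{ya}|P_{xy}|^2\le\sum_xT_{xa}^2(P^2)_{xx}\le CQ_a\le C\varepsilon^{28\alpha}.$$
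Since $\varepsilon\sum_a\mathsf g_a^*\mathsf g_a\le C$, it follows that $\|\sum_aJ_a^*J_a\|\le C\varepsilon^{14\alpha}$. Also $\|J_a\|_{S_2}\le C$, so $\operatorname{tr}\sum_aJ_a^*J_a\le C\varepsilon^{-r}$ by (16). Combining these two bounds,
$$\Big\|\sum_aJ_a^*J_a\Big\|_{S_p}\le C\varepsilon^{14\alpha(1-1/p)-r/p}\le C\varepsilon^\alpha.$$
The same bound holds for $\sum_aJ_aJ_a^*$, because each $J_a$ is symmetric.

Put $Z=(1-J)^{-1}-1$ and $Z_a=(1+Z)J_a(1+Z)$. We have the identity
$$(1+Z)\big[J\chi J-\tfrac12(\chi J+J\chi)\big](1+Z)=-\tfrac12(\chi Z+Z\chi).$$
Since $\frac d{dt}u^{-1/2}=\frac12\chi u^{-1/2}$, this term cancels in the equation for $\Xi=u^{-1/2}Zu^{-1/2}$:
$$d\Xi=u^{-1/2}\Big(Z'dt+\sum_aZ_a\,dW_a\Big)u^{-1/2},\qquad Z'=(1+Z)\Big[J'+\sum_aJ_a(1+Z)J_a\Big](1+Z).$$
The preceding bounds give $\|Z'\|+\|\sum_aZ_a^*Z_a\|_{S_p}\le C\varepsilon^\alpha$.

The entrywise real and imaginary parts of $Z_a$ are real symmetric, and the sum of their squares is the entrywise real part of $Z_a^*Z_a$. So Lemma 8, with $u^{-1}$ in place of $A$, applies to the real and imaginary parts of $\Xi_t-\Xi_{t_0}$. Take $\theta=\delta/8$ and recall that $u\le u^0$. Outside an event of probability $C'\varepsilon_0^{\alpha p}$,
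$$\|Z_\tau\|\le\|Z_{t_0}\|+\delta/4<\delta/2.$$
Since $J=Z(1+Z)^{-1}$, this implies $\|J_\tau\|<\delta$.

### 3.8 Condition (e)

This is the central step. Fix $f\in\mathbb R^\Omega$, and put
$$\mathsf F=[f,\hat G],\qquad d_x=\sum_{y\in\mathbb Z^2}|\mathsf F_{xy}|^2,\qquad\text{so that}\quad\sum_{x\in\mathbb Z^2}d_x=2\mathcal E(f).$$

**The drift of $L$.** There are three contributions to the drift of $\mathcal E(f)$.

1. The variation of $w$ contributes $\sum_a\dot w_ad_a/w_a$.

2. The Itô term in $T_{xy}$ is $\varepsilon\sum_aT_{xa}T_{ay}$. Write $f_x-f_y=(f_x-f_a)-(f_y-f_a)$ and use (4). The resulting contribution is
$$\varepsilon\sum_a\Big[\rho_a\frac{d_a}{w_a}-\frac{(Lf)_a^2}{w_a^2}\Big].$$

3. The term $D$ contributes $\operatorname{Re}\operatorname{tr}(\mathsf F^*[f,\hat Gb\hat G])$, where $b=2\varepsilon\chi Y/w$. Since $b$ commutes with $f$, we have $[f,\hat Gb\hat G]=\mathsf Fb\hat G+\hat Gb\mathsf F$. So this contribution is $O(\varepsilon^{11\alpha})\mathcal E(f)$.

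Now $\dot w_a+\varepsilon\rho_a=2\varepsilon\operatorname{Im}Y_a$. So the terms containing $d_a$ in the first two contributions also add up to $O(\varepsilon^{11\alpha})\mathcal E(f)$. We conclude that
$$dL=(-L\dot AL+L')\,dt+\sum_aL_a\,dW_a,\qquad-C\varepsilon^{11\alpha}L\le L'\le C\varepsilon^{11\alpha}L, \tag{22}$$
with real symmetric matrices $L'$ and $L_a$.

**The noise of $L$.** From $(Lf)_x=\sum_{y\in\mathbb Z^2}w_xw_yT_{xy}(f_x-f_y)$ and (17),
$$(L_af)_x=-2\sqrt{w_x}\,\operatorname{Re}(G_{xa}z_{xa}),\qquad z_{xa}=\sqrt{\varepsilon/w_a}\sum_{y\in\mathbb Z^2}\overline{\mathsf F_{xy}}\,\hat G_{ya}.$$
Since $\|\hat G\|\le1$ and $\|\hat G\delta_a\|^2=w_a\rho_a$,
$$\sum_a|z_{xa}|^2\le Cd_x,\qquad|z_{xa}|^2\le C\varepsilon d_x. \tag{23}$$

For $0<\theta\le\varepsilon$, let $\Pi_\theta$ be the indicator of $\{x\in\Omega:u_x\le\theta\}$. By (23) and (18), each $x$ in this set satisfies
$$\sum_aT_{xa}|z_{xa}|^2\le\Big(\sum_aT_{xa}^2\Big)^{1/2}\Big(\sum_a|z_{xa}|^4\Big)^{1/2}\le C\sqrt{Q_x}\,d_x\le C\theta^{14\alpha}d_x .$$
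Therefore
$$\sum_a\|u^{-1/2}\Pi_\theta L_af\|^2\le C\theta^{14\alpha}\mathcal E(f).$$

Next, the vector $\Pi_\theta\sqrt w\,G\delta_a$ has $\ell^2$ norm at most $C$ and $\ell^\infty$ norm at most $C\sqrt\theta$. So its $\ell^{2q/(q-2)}$ norm is at most $C\theta^{1/q}$. By Hölder's inequality and (23),
$$\sum_a\|\Pi_\theta L_af\|_{q'}^2\le C\theta^{2/q}\sum_{x,a}|z_{xa}|^2\le C\theta^{14\alpha}\mathcal E(f).$$
Inserting the last two bounds in (20) gives
$$\sum_a\|K^{1/2}\Pi_\theta L_af\|^2\le C\theta^{14\alpha}\langle f,Lf\rangle. \tag{24}$$

Put $\hat L_a=K^{1/2}L_aK^{1/2}$ and $\mathsf M=\sum_a\hat L_a^2$. Since $\Pi_\varepsilon=1$, (24) gives $\|\mathsf M\|\le C\varepsilon^{14\alpha}$.

For smaller $\theta$, consider the functions $f$ with $(1-\Pi_\theta)L_af=0$ for all active $a$. By (16), they form a subspace of codimension at most $\theta^{-2r}$. By (24) and the min–max principle, $\mathsf M$ has at most $\theta^{-2r}$ eigenvalues above $C\theta^{14\alpha}$. Summing over $\theta=2^{-j}\varepsilon$, $j\ge0$, gives
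$$\|\mathsf M\|_{S_p}\le C\varepsilon^{14\alpha-2r/p}\le C\varepsilon^\alpha. \tag{25}$$

**The inverse.** By (22) and Itô's formula,
$$d(K-A)=K^{1/2}\Big[\big(\mathsf M-K^{1/2}L'K^{1/2}\big)dt-\sum_a\hat L_a\,dW_a\Big]K^{1/2}.$$
Let $U=A^{-1/2}K^{1/2}$. By (e), $\|U\|^2\le2$, and hence $\sum_a(U\hat L_aU^*)^2\le2U\mathsf MU^*$. By (22) and (25), Lemma 8 applies to $X=K-A$ with $\beta=C\varepsilon^\alpha$. So equality in (e) at time $\tau$ has probability at most $C'\varepsilon_0^{\alpha p}$.

### 3.9 Conclusion

With probability at least $1-C'\varepsilon_0^{\alpha p}\ge1-\varepsilon_0^N$, we have $\tau=t_1$. At that time $u\equiv\eta$ and $\|G\|\le C/\eta$. By (4), $\eta\|G\delta_x\|^2\asymp\rho_x\asymp1$ for $x\in\Omega$.

Let $G'=(\Delta+V-E-i\eta)^{-1}$. The identities
$$G'-G=\eta G'(i-n)G=\eta G(i-n)G'$$
give $\|G'\delta_x\|\asymp\|G\delta_x\|$. Hence $\operatorname{Im}G'_{xx}=\eta\|G'\delta_x\|^2\asymp1$. The constants in this subsection depend only on $I$, since $n_x$ and $G_{xx}$ are within $\frac12\operatorname{Im}m$ of $m$. This proves Proposition 3. ∎

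## 4. Proofs of the theorems

### Proof of Theorem 1

Let $s=\lambda^2v^2$. Choose $l\ge1$ with $s\in\ell^l$, and a Lipschitz constant $C_0\ge1$ for $1/s$. Fix a site $x$ and a compact interval $I\subset(-4,4)\setminus\{0\}$.

**Positivity for a modified operator.** Take $\varepsilon_0<1$ as in Proposition 3, with $r=12l+1$ and $N=1$, and so small that $\varepsilon_02^{12l}\sum s^l\le1$. Put
$$\bar s=\min(s,\varepsilon_0/2),\qquad\bar H=\Delta+\bar s^{1/2}\omega .$$
The functions $s$ and $\bar s$ are positive and differ at only finitely many sites. So the potentials of $H$ and $\bar H$ have equivalent laws.

For small $\eta>0$, set
$$u^0=\eta+(\bar s-\eta^{12})_+,\qquad\Omega=\{\bar s>\eta^{12}\}\ni x .$$
We have $u^0\ge\bar s$ and $|u_y^0-u_{y'}^0|\le|\bar s_y-\bar s_{y'}|$, so $1/u^0$ is $C_0$-Lipschitz. On $\Omega$ we have $u^0\le\min(\varepsilon_0,2s^{1/12})$, so $\sum_\Omega(u^0)^r\le1$. Thus Proposition 3 applies to $V=(u^0-\eta)^{1/2}\omega$.

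Moreover,
$$\|V-\bar s^{1/2}\omega\|_\infty\le\eta^3\sup_ys_y^{1/4}|\omega_y|.$$
The supremum is almost surely finite, because $\mathbb E\sum_ys_y^l|\omega_y|^{4l}<\infty$. So the resolvents of $\Delta+V$ and $\bar H$ at $E+i\eta$ differ by $O(\eta)$, almost surely.

By Fubini's theorem, for almost every $E$ the boundary value of $(\bar H-z)^{-1}_{xx}$ at $E$ exists almost surely. Letting $\eta\downarrow0$, we find for almost every $E\in I$ that
$$\mathbb P\big(\operatorname{Im}(\bar H-E-i0)^{-1}_{xx}>0\big)\ge1-\varepsilon_0 .$$
By equivalence of the laws, the event
$$\mathcal A_E=\{\operatorname{Im}(H-E-i0)^{-1}_{xx}>0\}$$
has positive probability. Since $I$ was arbitrary, this holds for almost every $E\in[-4,4]$.

**A zero–one law.** Now let $V$ denote the potential of $H$. For a finite set $F\ni x$, the Schur complement formula gives
$$1_F(H-z)^{-1}1_F=(V_F-\Gamma_F(z))^{-1}.$$
Here $\Gamma_F$ is a matrix Herglotz function that depends only on the potential outside $F$. For almost every $E$, the boundary values $\Gamma_F(E+i0)$ exist almost surely for all $F$.

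Fix such an $E$ and condition on the potential outside $F$. Then $\det(V_F-\Gamma_F(E+i0))$ is a nonzero polynomial in $V_F$. Off its zero set, $\operatorname{Im}(H-E-i0)^{-1}_{xx}$ is a nonnegative rational function of $V_F$. It either vanishes identically or is positive almost everywhere.

Thus $\mathcal A_E$ is independent of $V_F$ for every $F$, and so it has probability zero or one. We conclude that $\mathbb P(\mathcal A_E)=1$ for almost every $E\in[-4,4]$. By Fubini's theorem, the absolutely continuous part of $\mu_x$ almost surely has positive density almost everywhere on $[-4,4]$.

**Absence of singular spectrum.** This is the standard rank-one argument [SW]. Let $\mathcal Z$ be the set of $E\in[-4,4]$ at which $\Gamma_{\{x\}}$ does not have a finite boundary value with positive imaginary part. This set does not depend on $V_x$. By what we have just proved, it almost surely has Lebesgue measure zero.

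On $[-4,4]\setminus\mathcal Z$, the function $(H-z)^{-1}_{xx}=(V_x-\Gamma_{\{x\}}(z))^{-1}$ has finite boundary values. So the singular part of $\mu_x$ in $[-4,4]$ is carried by $\mathcal Z$. The spectral averaging identity gives
$$\int_{\mathbb R}\mu_x(\mathcal Z)\,dV_x=|\mathcal Z|=0.$$
Since $V_x$ has a density, $\mu_x(\mathcal Z)=0$ almost surely. Intersecting these events over all $x$ proves the theorem. ∎

### Proof of Theorem 2

Put $\eta=\lambda^N$, $B=\{|x|\le\eta^{-2}\}$ and $\Omega=\{|x|\le2\eta^{-2}\}$. Define
$$\frac1{u_x^0}=\min\Big(\frac1\eta,\ \frac1{\lambda^2+\eta}+\operatorname{dist}(x,B)\Big).$$
For small $\lambda$, (1) holds with $C_0=1$, $r=3N$ and $\varepsilon_0=2\lambda^2$. The operator $H'=\Delta+(u^0-\eta)^{1/2}\omega$ has the same potential as $H$ on $B$.

Apply Proposition 3, with $2N$ in place of $N$, at the $O(1/\eta)$ points $E'$ of an $\eta$-net of $I$. With probability at least $1-\lambda^N$, we get $\operatorname{Im}(H'-E'-i\eta)^{-1}_{xx}\le C_I$ for all these $E'$ and all $x\in\Omega$.

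Let $|x|\le1/\eta$ and $\psi=(H'-E'-i\eta)^{-1}\delta_x$. Then
$$(H-E'-i\eta)1_B\psi=\delta_x+[\Delta,1_B]\psi .$$
Apply (5) with $u\equiv\eta$, $\Sigma=i\eta$ and $\varphi_y=e^{\gamma_0\eta|y-x|}$. It shows that the last term has norm at most $C\eta^{-1}e^{-c/\eta}$. Hence $\operatorname{Im}(H-E'-i\eta)^{-1}_{xx}\le2C_I$, and so
$$\mu_x([E'-2\eta,E'+2\eta])\le10C_I\eta.$$
Every interval $[E-\eta,E+\eta]$ with $E\in I$ lies in one of these intervals. ∎
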